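\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem*{Proposition}{Proposition}
\newtheorem*{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[The doubling map model]{Smooth density of states and Poisson statistics for the doubling map model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the discrete Schr\"odinger operator with potential $\lambda f(b^nx)$, where $b\ge2$ is an integer and $f$ is a smooth function on the circle that is not cohomologous to a constant. Given $k\ge1$, we prove for all small $\lambda>0$ that the integrated density of states and the Lyapunov exponent are $C^k$ on the whole real line, and that the local eigenvalue statistics are Poisson at every energy where the Lyapunov exponent is positive. Both results come from showing that the projectivized cocycle is virtually expanding in the sense of Tsujii.
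\end{abstract}

\maketitle

\section{Introduction}
The Schr\"odinger operator with potential $\lambda\cos(2\pi 2^nx)$ is a basic test of the belief that a chaotic deterministic potential acts like a random one. At weak coupling, positivity of the Lyapunov exponent goes back to Chulaevsky and Spencer \cite{CS}. Bourgain and Schlag \cite{BS} proved localization and H\"older continuity of the integrated density of states away from the band center and edges, and Avila, Damanik and Zhang \cite{ADZ1,ADZ2} extended positivity and localization to a large class of models. For independent potentials with a regular density, two finer facts are classical: the density of states is smooth \cite{ST}, and the local eigenvalue statistics are Poisson \cite{Mo,Mi}. The proofs average over the potential at one site with the other sites fixed, which is impossible for the doubling map. As far as we know, neither fact has been proved for this model, and even absolute continuity of the density of states has remained open. The model has only one random bit per site, like the Anderson--Bernoulli model. There the density of states has a singular part at large coupling \cite{CKM}, while Bourgain \cite{B1,B2} obtained smoothness and Poisson statistics for a class of small algebraic couplings.

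In this paper we prove both facts for the doubling map at every sufficiently small coupling. We use the idea of Tsujii \cite{T} that a transfer operator has a small essential spectrum on Sobolev spaces as soon as each covector is expanded on average over the preimages. The action of the transfer matrices on directions defines a covering map of a torus, which is not expanding. But different pasts produce different slopes on this torus, so a given covector escapes expansion for only exponentially few pasts. This takes the place of single-site averaging. The results are stated in the next section and proved in the two that follow. The expansion on average is verified in the appendix.

\section{Main result}
Let $\T=\R/\Z$ and $Tx=bx$ with an integer $b\ge2$. Let $f:\T\to\R$ be $C^\infty$ and let $\lambda>0$. For $x\in\T$ we consider the $L\times L$ matrix
\[
(H_{x,L}\psi)_n=\psi_{n+1}+\psi_{n-1}+\lambda f(T^nx)\psi_n,\qquad 0\le n<L,\quad \psi_{-1}=\psi_L=0 .
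\]
Its eigenvalues are simple and lie in $\Sigma=[-2-\lambda\|f\|_\infty,\,2+\lambda\|f\|_\infty]$. Put
\[
A_E(x)=\begin{pmatrix}E-\lambda f(x)&-1\\1&0\end{pmatrix},\qquad A^n_E(x)=A_E(T^{n-1}x)\cdots A_E(x).
\]
The integrated density of states and the Lyapunov exponent are
\begin{align*}
N(E)&=\lim_{L\to\infty}\frac1L\int_\T\#\{\text{eigenvalues of $H_{x,L}$ less than }E\}\,dx,\\
\gamma(E)&=\lim_{n\to\infty}\frac1n\int_\T\log\|A_E^n(x)\|\,dx .
\end{align*}

The matrix $A_E(x)$ is the rotation by $\pi/2$ followed by a horizontal shear. Let $g_{x,E}:\R\to\R$ be its action on the angle of $e_\theta=(\cos\theta,\sin\theta)$, obtained by adding $\pi/2$ and then applying the lift of the shear that fixes $\pi\Z$. This diffeomorphism commutes with the translation by $\pi$ and satisfies
\begin{equation}\label{eq:dg}
\partial_\theta g=|A_E(x)e_\theta|^{-2},\qquad \partial_Eg=-\sin^2g,\qquad \partial_xg=\lambda f'(x)\sin^2g .
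\end{equation}
We write $g^n_{x,E}=g_{T^{n-1}x,E}\circ\dots\circ g_{x,E}$. On $M=\T\times(\R/\pi\Z)$ we have the covering map
\[
F_E(x,\theta)=(Tx,\,g_{x,E}(\theta)).
\]
Give $M$ the flat metric $\lambda^2dx^2+d\theta^2$. For a smooth covering map $G$ of $M$ with non-vanishing Jacobian $JG$, Tsujii \cite{T} introduced the quantity
\begin{equation}\label{eq:B}
B^{2s}(G)=\sup_{q\in M}\ \sup_{0\ne\xi\in T_q^*M}\ \sum_{G(p)=q}\frac1{|JG(p)|}\left(\frac{|\xi|}{|(D_pG)^*\xi|}\right)^{2s},
\end{equation}
and called $G$ $s$-virtually expanding if $B^{2s}(G^n)<1$ for some $n$. We need this property with a margin that absorbs the growth of the matrices.

\begin{Definition}
Let $k\ge1$ be an integer and put $K_n=\sup_x\|A^n_E(x)\|^2$. The energy $E$ is \emph{$k$-regular} if, for some $n\ge1$,
\[
K_n^3<b^n\qquad\text{and}\qquad K_n^{24}\,B^{2s}(F_E^n)<1\quad\text{for }s=2,3,\dots,k+2 .
\]
\end{Definition}

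We say that $f$ is cohomologous to a constant if $f-(U\circ T-U)$ is constant for some continuous $U$. The function $\cos2\pi x$ is not, because its value at the fixed point $0$ differs from its mean. The next proposition is proved in the appendix.

\begin{Proposition}
Let $k\ge1$. All energies in $\Sigma$ are $k$-regular in each of the following cases.
\begin{enumerate}
\item[(a)] $f$ is not cohomologous to a constant and $0<\lambda<\lambda_0(b,f,k)$.
\item[(b)] $\lambda>0$ is arbitrary, every level set of $f'$ has Lebesgue measure zero, and $b\ge b_0(\lambda,f,k)$.
\end{enumerate}
\end{Proposition}

We can now state the two results.

\begin{Theorem}\label{th:1}
Suppose that all energies in $\Sigma$ are $k$-regular, as in the cases {\rm(a)} and {\rm(b)}. Then $N$ and $\gamma$ are of class $C^k$ on $\R$.
\end{Theorem}

\begin{Theorem}\label{th:2}
Suppose that all energies in $\Sigma$ are $1$-regular and that $\gamma(E_0)>0$. Let $x$ be uniformly distributed on $\T$. Then, as $L\to\infty$, the point process
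\[
\sum_{E\in\operatorname{spec}H_{x,L}}\delta_{L(E-E_0)}
\]
converges in law to the Poisson process on $\R$ of intensity $N'(E_0)$.
\end{Theorem}

\begin{Remark}
There is no arithmetic condition on $\lambda$ or $E_0$, and Theorem \ref{th:1} covers the band center and the spectral edges. The role of the hypothesis $\gamma(E_0)>0$ is explained in the last section.
\end{Remark}

\begin{Remark}
On the dynamical side, the closest results are those of Avila, Gou\"ezel and Tsujii \cite{AGT} on smooth densities of solenoidal attractors, of Zhiyuan Zhang \cite{Z} on smooth dependence of the invariant density near a stably ergodic circle extension, and of Castorrini and Liverani \cite{CL} on fast--slow systems. Our map is a direct product at $\lambda=0$, so we are not perturbing a map of the kind treated in \cite{Z}. The factor $\lambda$ in the metric is chosen so that \eqref{eq:B} has a non-degenerate limit as $\lambda\to0$; cones are rescaled for a similar purpose in \cite{CL}.
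\end{Remark}

\begin{Corollary}
In the cases {\rm(a)} and {\rm(b)} with $k=1$, and in particular for the potential $\lambda\cos(2\pi2^nx)$ with small $\lambda>0$, the measure $dN$ has a continuous density. The local eigenvalue statistics are Poisson with positive intensity at every point of an open set of full $dN$-measure.
\end{Corollary}
\begin{proof}
By Theorem \ref{th:1}, the set where both $\gamma$ and $N'$ are positive is open. It is proved in \cite{ADZ1} that, for non-constant H\"older $f$, the zeros of $\gamma$ form a discrete set. Hence our open set has full $dN$-measure, and Theorem \ref{th:2} applies at each of its points.
\end{proof}

\section{Proof of Theorem \ref{th:1}}\label{sec:3}
Outside $\Sigma$, the function $N$ is locally constant and $\gamma$ is analytic by the Thouless formula $\gamma(E)=\int\log|E-E'|\,dN(E')$. So it is enough to work near a $k$-regular energy $E_0$. Let $n$ be as in Definition. By continuity there are a compact interval $J$ with $E_0$ in its interior and constants $\beta<1<\Lambda$ such that
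\begin{equation}\label{eq:const}
\Lambda^3<b,\qquad\beta\Lambda^{12}<1,
\end{equation}
and such that $K_n<\Lambda^n$ and $B^{2s}(F_E^n)<\beta^{2n}$ for $E\in J$ and $s=2,\dots,k+2$. From now on all energies belong to $J$. The letters $C$ and $c$ denote positive constants that may depend on $b,f,\lambda,k,J$, but not on the energies or the numbers of iterates. In particular $\|A_E^j(x)\|^2\le C\Lambda^j$ for all $j\ge0$.

Integrals over $M$ refer to the normalized Lebesgue measure. Let
\[
P_Eu(q)=\sum_{F_E(p)=q}\frac{u(p)}{JF_E(p)}
\]
be the transfer operator. It preserves integrals and does not increase the $L^1$ norm. Let $D$ be the Fourier multiplier on $M$ with symbol $(1+|\xi|^2)^{1/2}$, and let $\|u\|_s=\|D^su\|_{L^2}$ be the norm of $H^s(M)$. Recall that $H^2(M)\subset C^0(M)$. The first lemma is Tsujii's estimate. We include a proof because we need it uniformly in $E$.

\begin{Lemma}\label{lem:LY}
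For $s=2,\dots,k+2$ and $j\ge0$ we have
\[
\|P_E^ju\|_s\le C\beta^j\|u\|_s+C\|u\|_{L^1}.
\]
\end{Lemma}
\begin{proof}
Put $G=F_E^n$, $P=P_E^n$ and $R=D^sPD^{-s}$. The $L^2$ adjoint of $P$ is $u\mapsto u\circ G$. If $\mathcal K$ is the Schwartz kernel of $D^{-2s}$, that of $PD^{-2s}P^*$ is
\[
(q,q')\longmapsto\sum_{G(p)=q}\ \sum_{G(p')=q'}\frac{\mathcal K(p,p')}{JG(p)\,JG(p')} .
\]
Since $\mathcal K$ is smooth off the diagonal, a term can be singular only when $q$ and $q'$ are close and $p$ and $p'$ belong to the same local inverse branch. By the change of variables formula \cite[Ch.~2]{Ta}, the operator $RR^*=D^sPD^{-2s}P^*D^s$ is therefore pseudo-differential of order $0$, and its principal symbol is the sum in \eqref{eq:B}. As $E$ ranges over $J$, these operators form a bounded family in that class. G\r{a}rding's inequality gives $\beta_1<\beta$ and $C$, independent of $E$, with
\[
\|R^*v\|_{L^2}^2\le\beta_1^{2n}\|v\|_{L^2}^2+C\|v\|_{-1/2}^2 .
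\]
Let $\Pi$ be the projection onto the Fourier modes above a large threshold. Then $\|\Pi R\|=\|R^*\Pi\|\le\beta^n$, that is, $\|\Pi Pu\|_s\le\beta^n\|u\|_s$. Each of the finitely many other Fourier coefficients of $Pu$ is at most $\|u\|_{L^1}$ in modulus. Thus $\|Pu\|_s\le\beta^n\|u\|_s+C\|u\|_{L^1}$, and the lemma follows by iteration.
\end{proof}

A virtually expanding map can have several peripheral eigenvalues. In our case they are ruled out because the maps on the fibers are projective.

\begin{Lemma}\label{lem:gap}
If $s\in\{2,\dots,k+2\}$ and $\int_Mu=0$, then $\|P_E^ju\|_s\le Ce^{-cj}\|u\|_s$.
\end{Lemma}
\begin{proof}
We first fix $E$ and drop it from the notation. By Lemma \ref{lem:LY}, $P$ is power bounded on $H^s$. Since $H^s$ embeds compactly in $L^1$, the same lemma and Hennion's theorem \cite{H} show that its essential spectral radius is at most $\beta$. Hence the eigenfunctions with eigenvalues of modulus one span a finite dimensional space $V$, and $\operatorname{dist}(P^ju,V)\to0$ for each $u\in H^s$. An $L^1$ eigenfunction $w$ with eigenvalue $z$ of modulus one also lies in $V$, because $\|w-z^{-j}P^ju\|_{L^1}\le\|w-u\|_{L^1}$ for all smooth $u$.

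Suppose that $0\ne u\in H^s$, $\int_Mu=0$ and $Pu=zu$ with $|z|=1$. The complex measures $\nu_x=u(x,\theta)\,d\theta$ satisfy
\begin{equation}\label{eq:stat}
z\nu_x=\frac1b\sum_{Ty=x}(g_y)_*\nu_y .
\end{equation}
Iterating this and using the equidistribution of $T^{-j}x$, we see that every $\nu_x$ has total mass zero. On measures of mass zero with continuous density, consider the form
\[
\mathcal E(\nu)=-\iint\log|\sin(\theta-\theta')|\,d\nu(\theta)\,d\bar\nu(\theta') .
\]
It is positive definite, since $-\log|2\sin t|=\sum_{j\ge1}j^{-1}\cos2jt$. If $g$ is the action on angles of a matrix $A\in SL_2(\R)$, then
\begin{equation}\label{eq:sin}
|\sin(g(\theta)-g(\theta'))|=\frac{|\sin(\theta-\theta')|}{|Ae_\theta|\,|Ae_{\theta'}|},
\end{equation}
so $\mathcal E(g_*\nu)=\mathcal E(\nu)$ when $\nu$ has mass zero. Therefore \eqref{eq:stat} gives $\mathcal E(\nu_x)\le b^{-1}\sum_{Ty=x}\mathcal E(\nu_y)$. The two sides are continuous in $x$ and have the same integral, so they are equal. Strict convexity yields $(g_y)_*\nu_y=z\nu_{Ty}$, that is,
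\[
u=z\,(u\circ F)\,\partial_\theta g .
\]
It follows that $P|u|=|u|$. It also follows that $\int|u(x,\theta)|\,d\theta$ is $T$-invariant, and hence a positive constant. Define the continuous function $\Phi$ on $M$ by
\[
\partial_\theta\Phi=u,\qquad\int\Phi(x,\theta)\,|u(x,\theta)|\,d\theta=0\quad\text{for all }x.
\]
The function $z\,\Phi\circ F$ has the same two properties, so it equals $\Phi$. Hence $P(\Phi^j|u|)=z^j\Phi^j|u|$ for all $j\ge0$. These functions are linearly independent, because $\partial_\theta\Phi\ne0$ on the open set $\{u\ne0\}$. This contradicts $\dim V<\infty$. So the lemma holds for each fixed $E$.

For the uniformity we argue as in \cite{KL}. Given $E$ and $\varepsilon>0$, take $j$ with $\beta^j\le\varepsilon$ and $\|P_E^ju\|_{L^1}\le\varepsilon\|u\|_s$ for all $u$ of mean zero. Since $\|(P^j_{E'}-P^j_E)u\|_{L^1}\le C_j|E'-E|\,\|u\|_s$, we have $\|P_{E'}^ju\|_{L^1}\le2\varepsilon\|u\|_s$ for $E'$ near $E$. Lemma \ref{lem:LY}, applied to $P^j_{E'}u$, gives $\|P_{E'}^{2j}u\|_s\le C\varepsilon\|u\|_s$. Choose $\varepsilon$ with $C\varepsilon\le1/2$ and cover $J$ by finitely many such neighborhoods.
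\end{proof}

Now write $P_E^{j+1}1-P_E^j1=P_E^j(P_E1-1)$ and differentiate $i\le k$ times in $E$. The function $P_E1-1$ and its derivatives in $E$ are smooth and have mean zero. For $l\ge1$, the operator $\partial_E^lP_E$ is bounded from $H^s$ to $H^{s-l}$ and takes values in the functions of mean zero. By the Leibniz rule we get $(j+1)^i$ terms. Each contains at most $i+1$ powers of $P_E$, with total exponent at least $j-i$. Starting in $H^{k+2}$, we can let each of these powers act on functions of mean zero in some $H^s$ with $2\le s\le k+2$. By Lemma \ref{lem:gap}, each term has $H^2$ norm at most $Ce^{-cj}$. Summing over $j$, we obtain $h_E=\lim_jP^j_E1\in H^2$ such that
\begin{equation}\label{eq:conv}
E\mapsto P_E^j1-h_E\quad\text{has norm at most $Ce^{-cj}$ in }C^k(J,H^2(M)).
\end{equation}
In particular $h_E$ is an invariant probability density, and $E\mapsto h_E$ is $C^k$.

It remains to express $N$ and $\gamma$ by $h_E$. A number $E$ is an eigenvalue of $H_{x,L}$ if and only if $g^L_{x,E}(0)\in\pi/2+\pi\Z$. As a function of $E\in\R$, this angle is strictly decreasing by \eqref{eq:dg} and tends to $0$ at $+\infty$. Hence
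\begin{equation}\label{eq:count}
\#\bigl(\operatorname{spec}H_{x,L}\cap[E,\infty)\bigr)=\kappa\bigl(g^L_{x,E}(0)\bigr),\qquad\kappa(\theta):=\lfloor\theta/\pi+1/2\rfloor .
\end{equation}
Put $\omega_E(x,\theta)=g_{x,E}(\theta)-\theta$, which is a smooth function on $M$. The quantities $g^L_{x,E}(\theta)-\theta$ and $\log|A_E^L(x)e_\theta|$ are the Birkhoff sums under $F_E$ of $\omega_E$ and $\log|A_E(x)e_\theta|$. Their averages in $\theta$ differ from $g^L_{x,E}(0)$ and $\log\|A^L_E(x)\|$ by bounded amounts. Therefore
\begin{equation}\label{eq:N}
\pi(1-N(E))=\int_M\omega_E\,h_E,\qquad\gamma(E)=\int_M\log|A_E(x)e_\theta|\;h_E .
\end{equation}
Both right-hand sides are $C^k$ in $E$. This proves Theorem \ref{th:1}.

\section{Proof of Theorem \ref{th:2}}
As in \cite{Mo,Mi}, we approximate the eigenvalue process by a sum of independent processes attached to short blocks. We count eigenvalues by the relative winding of the angles at two energies, a method also used in \cite{KS}. The usual Wegner and Minami estimates are replaced by Lemmas \ref{lem:W} and \ref{lem:M}.

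The statement is trivial for $E_0\notin\Sigma$. So let $E_0\in\Sigma$ and keep the notation of Section \ref{sec:3} with $k=1$, shrinking $J$ so that $\gamma>0$ on $J$. From \eqref{eq:dg}, the chain rule and $1<\Lambda<b$ we obtain a constant $C_0$ with
\begin{equation}\label{eq:der}
|\partial_\theta g^j_{x,E}|+|\partial_Eg^j_{x,E}|\le C_0\Lambda^j,\qquad|\partial_xg^j_{x,E}|\le C_0b^j .
\end{equation}
Let $\phi_0,\phi_1,\dots$ be uniformly distributed on $[0,\pi)$, independent of each other and of $x$. For $0\le m\le n$ and $I=[E,E')$ we put
\begin{gather*}
\theta_{m,n}(E)=g^{n-m}_{T^mx,E}(\phi_m),\qquad
X_{m,n}(I)=\kappa(\theta_{m,n}(E))-\kappa(\theta_{m,n}(E')),\\
\Delta_n(I)=\theta_{0,n}(E)-\theta_{0,n}(E')\ge0 .
\end{gather*}
Thus $X_{m,n}$ counts the eigenvalues on the block $[m,n)$ with a random boundary condition on the left. It has the law of $X_{0,n-m}$. Since each $g_{x,E}$ increases $\kappa$ by $0$ or $1$, we have $0\le X_{m,n}(I)\le n-m$. The point $(T^nx,\theta_{m,n}(E))\in M$ has the density $P_E^{n-m}1$, which is at most $C$.

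\begin{Lemma}\label{lem:W}
Both $\EE X_{0,n}(I)$ and $\pi^{-1}\EE\Delta_n(I)$ equal $n(N(E')-N(E))+O(|I|)$, uniformly in $n\ge1$. In particular they are at most $Cn|I|$.
\end{Lemma}
\begin{proof}
We have $\EE\theta_{0,n}(E)=\pi/2+\sum_{j<n}\int_M\omega_EP_E^j1$. By \eqref{eq:conv} and \eqref{eq:N}, its derivative in $E$ is $-\pi nN'(E)+O(1)$. The function $\chi(\theta)=\kappa(\theta)-\theta/\pi$ is bounded and $\pi$-periodic. So $\EE\chi(\theta_{0,n}(E))=\int_M\chi P^n_E1$ has a uniformly bounded derivative, again by \eqref{eq:conv}.
\end{proof}

Conditioning on the first digits of $x$ produces measures on curves instead of densities, so we next treat those. Call $w:[0,1)\to\R$ \emph{admissible} if its Lipschitz constant is at most $C_0$.

\begin{Lemma}\label{lem:curve}
There is $\alpha\in(0,1)$ such that the following hold for every admissible $w$.
\begin{enumerate}
\item[(i)] For every Lipschitz function $\varphi$ on $M$ and $j\ge0$,
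\[
\left|\int_0^1\varphi\bigl(F_E^j(y,w(y))\bigr)\,dy-\int_M\varphi h_E\right|\le Ce^{-cj}\bigl(\|\varphi\|_\infty+\operatorname{Lip}\varphi\bigr).
\]
\item[(ii)] If $0<\delta\le1$ and $E\le E'\le E+\delta$, then for all $n\ge0$
\[
\int_0^1\bigl(g^n_{y,E}(w(y)+\delta)-g^n_{y,E'}(w(y))\bigr)\,dy\le C\bigl(\delta^{2\alpha}+n(E'-E)\bigr),
\]
and the integrand is non-negative.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) We may assume that $j$ is large. Put $\rho=\Lambda^{-2j}$. Mollify $w$ at the scale $\rho$, thicken its graph vertically by a bump function of width $\rho$, cut off smoothly within $\rho$ of $y=0,1$, and normalize. We get a probability density $u$ with $\|u\|_2\le C\rho^{-3}$. It is supported within vertical distance $C\rho$ of the graph of $w$, and its marginal in $y$ is $C\rho$-close to $1$ in $L^1$. By \eqref{eq:der}, the first integral in (i) differs from $\int_M\varphi P_E^ju$ by at most $C\rho\Lambda^j(\|\varphi\|_\infty+\operatorname{Lip}\varphi)$, and $\rho\Lambda^j=\Lambda^{-j}$. By Lemma \ref{lem:LY} and \eqref{eq:const},
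\[
\|P_E^{\lceil j/2\rceil}u\|_2\le C\beta^{j/2}\Lambda^{6j}+C\le C .
\]
Applying Lemma \ref{lem:gap} to $P_E^{\lceil j/2\rceil}u-h_E$ gives $\|P_E^ju-h_E\|_2\le Ce^{-cj}$, and (i) follows.

(ii) The integrand is non-negative by \eqref{eq:dg}. The integral equals $\delta+\sum_{j<n}d_j$, where
\[
d_j=\int_0^1\Bigl(\omega_E\bigl(F_E^j(y,w(y)+\delta)\bigr)-\omega_{E'}\bigl(F_{E'}^j(y,w(y))\bigr)\Bigr)dy .
\]
By \eqref{eq:der} we have $|d_j|\le C\Lambda^j\delta$. By (i) and \eqref{eq:N} we have $|d_j|\le C(E'-E)+Ce^{-cj}$. Use the first bound when $\Lambda^j\le\delta^{-1/2}$ and the second otherwise.
\end{proof}

By Lemma \ref{lem:W}, the difference $\Delta_n(I)$ reaches $\pi$ with probability $O(n|I|)$. The next lemma shows that going noticeably further costs an extra power of $|I|$.

\begin{Lemma}\label{lem:M}
We have $\PP\bigl(\Delta_n(I)\ge3\pi/2\bigr)\le Cn^3|I|^{1+\alpha}$.
\end{Lemma}
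\begin{proof}
We may assume that $\varepsilon=|I|$ is small. Write $\Delta_t=\Delta_t(I)$ and $d=\lceil\log_b(1/\varepsilon)\rceil$. Suppose that $\Delta_n\ge3\pi/2$, and let $t\le n$ be the first time with $\Delta_t\ge\pi$. Since $g$ is increasing, commutes with the translation by $\pi$ and satisfies $|\partial_Eg|\le1$, we have $\Delta_t\le\pi+\varepsilon$.

For fixed $\phi_0$ and $1\le t\le n$, let $\mathcal Q_t$ be the family of $b$-adic intervals of length $b^{-t-d}$ that contain a point $x$ with $|\Delta_t-\pi|\le\varepsilon$. We have just seen that these families cover the event. By \eqref{eq:der}, $|\Delta_t-\pi|\le C\varepsilon$ on the whole of each $Q\in\mathcal Q_t$. So the union of $\mathcal Q_t$ lies in $\{\Delta_t\ge1\}$. By Lemma \ref{lem:W}, its measure averaged over $\phi_0$ is at most $Cn\varepsilon$.

Fix $Q\in\mathcal Q_t$. By \eqref{eq:der} and $\Lambda^3<b$, on $Q$ we have
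\[
|\Delta_{t+i}-\pi|\le C\Lambda^d\varepsilon\le\delta:=\varepsilon^{1/2}\qquad\text{for }0\le i\le d .
\]
If $n\le t+d$, the event does not meet $Q$. Otherwise parametrize $Q$ by $y=T^{t+d}x\in[0,1)$. The function $w(y)=\theta_{0,t+d}(E')$ is admissible by \eqref{eq:der}, and monotonicity gives
\[
\Delta_n-\pi\le g^{n-t-d}_{y,E}(w(y)+\delta)-g^{n-t-d}_{y,E'}(w(y)).
\]
By Lemma \ref{lem:curve}(ii) and Markov's inequality, the event occupies a proportion at most $C(\varepsilon^\alpha+n\varepsilon)$ of $Q$. Sum over $Q$ and $t$, and average over $\phi_0$.
\end{proof}

The positivity of $\gamma$ is used only in the following lemma, which says that the angle forgets its initial value.

\begin{Lemma}\label{lem:sync}
Let $E\in J$ and $m,r\ge1$. Outside an event of probability at most $Ce^{-cr}$, there is an integer $j(E)$ such that, for all $n\ge m+r$,
\[
|\theta_{0,n}(E)-\theta_{m,n}(E)-\pi j(E)|\le\pi/4,\qquad\kappa(\theta_{0,n}(E))=\kappa(\theta_{m,n}(E))+j(E).
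\]
\end{Lemma}
\begin{proof}
The operators $P_{E,t}u=P_E(|A_E(x)e_\theta|^{-t}u)$ on $H^2$ are analytic in $t$, with bounds uniform in $E$. At $t=0$ they have the simple eigenvalue $1$, and Lemma \ref{lem:gap} gives a spectral gap and resolvent bounds that are uniform in $E$. By analytic perturbation theory and \eqref{eq:N}, the leading eigenvalue of $P_{E,t}$ is $1-t\gamma(E)+O(t^2)$. So for a small fixed $t>0$ we have
\[
\int_M|A^i_E(x)e_\theta|^{-t}=\int_MP_{E,t}^i1\le Ce^{-ci}\qquad(i\ge0),
\]
uniformly in $E$. After decreasing $c$, Markov's inequality shows that $|A_E^i(x)e_\theta|\ge e^{ci}$ outside a subset of $M$ of measure at most $Ce^{-ci}$.

The points $(T^mx,\theta_{0,m})$, $(T^mx,\phi_m)$ and $(T^nx,\theta_{m,n})$ have densities at most $C$. Together with \eqref{eq:sin}, this shows that
\[
|\sin(\theta_{0,n}-\theta_{m,n})|\le e^{-2c(n-m)},\qquad\operatorname{dist}(\theta_{m,n},\pi/2+\pi\Z)\ge e^{-c(n-m)}
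\]
outside an event of probability $Ce^{-c(n-m)}$. Remove these events for all $n\ge m+r$. We may assume that $r$ is large. The multiple of $\pi$ nearest to $\theta_{0,n}-\theta_{m,n}$ is then independent of $n\ge m+r$, because the maps $g_{x,E}$ are uniformly Lipschitz and commute with the translation by $\pi$. The two displayed inequalities give both claims.
\end{proof}

We draw two consequences. Let $n'\ge n>r$ and apply Lemma \ref{lem:sync} with $m=n-r$ at both endpoints of $I$. Outside an event of probability $Ce^{-cr}$,
\begin{equation}\label{eq:add}
X_{0,n'}(I)-X_{0,n}(I)=X_{n-r,n'}(I)-X_{n-r,n}(I).
\end{equation}
Outside the same event, $X_{0,n}(I)=X_{n-r,n}(I)+j(E)-j(E')$ and $\pi(j(E)-j(E'))\le\Delta_n(I)+\pi/2$. Hence $X_{0,n}(I)\le X_{n-r,n}(I)+1$ unless $\Delta_n(I)\ge3\pi/2$. By Lemmas \ref{lem:W} and \ref{lem:M},
\begin{equation}\label{eq:two}
\EE\bigl(X_{0,n}(I)-1\bigr)_+\le C\bigl(r|I|+n^4|I|^{1+\alpha}+ne^{-cr}\bigr).
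\end{equation}

We now finish the proof. Fix disjoint bounded intervals $[a_i,a_i')$, $1\le i\le p$, and put $I_i=E_0+L^{-1}[a_i,a_i')$. Let $I_*$ be the convex hull of their union. It suffices to show that the numbers of eigenvalues of $H_{x,L}$ in the $I_i$ converge jointly to independent Poisson variables with means $N'(E_0)(a_i'-a_i)$. Set
\[
r=\lceil(\log L)^2\rceil,\qquad\ell=r^2,\qquad q=\lfloor L/\ell\rfloor,\qquad Y_j=X_{j\ell,(j+1)\ell-r}\quad(1\le j<q).
\]

First we split $X_{0,L}$ into blocks. Cut $[0,L]$ at the points $j\ell+r$ and $(j+1)\ell-r$ for $1\le j<q$, and apply \eqref{eq:add} to each piece except the first. Outside an event of probability $Cqe^{-cr}$, the difference $X_{0,L}(I_i)-\sum_jY_j(I_i)$ is then a signed sum of terms $X_{m,n}(I_i)$. Two of them have $n-m\le2\ell$, and the other $O(q)$ have $n-m\le3r$. By Lemma \ref{lem:W} their total expectation is $O((\ell+qr)/L)=o(1)$. Hence $X_{0,L}(I_i)=\sum_jY_j(I_i)$ with probability tending to $1$.

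Next we make the blocks independent. The process $Y_j$ is a function of $\phi_{j\ell}$ and $y_j=T^{j\ell}x$. Let $\tilde y_j$ have the same first $\ell$ digits in base $b$ as $y_j$, followed by new independent uniform digits. Define $\tilde Y_j$ by replacing $y_j$ with $\tilde y_j$. The $\tilde Y_j$ are independent copies of $X_{0,\ell-r}$, and they are independent of $\phi_0$. The replacement changes the potential on the block by at most $\varepsilon=Cb^{-r}$. By monotonicity, the new final angle at energy $E$ lies between the old ones at the energies $E\pm\varepsilon$. So $\tilde Y_j(I_i)=Y_j(I_i)$ unless $Y_j([E-\varepsilon,E+\varepsilon))\ge1$ for an endpoint $E$ of $I_i$. By Lemma \ref{lem:W}, this happens for some $j$ with probability $O(Lb^{-r})$. Thus
\begin{equation}\label{eq:block}
\PP\Bigl(X_{0,L}(I_i)=\sum_j\tilde Y_j(I_i)\text{ for all }i\Bigr)\longrightarrow1 .
\end{equation}
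By Lemma \ref{lem:W} and \eqref{eq:two},
\[
\EE\tilde Y_j(I_i)=\frac\ell L\bigl(N'(E_0)(a_i'-a_i)+o(1)\bigr),\qquad\EE\bigl(\tilde Y_j(I_*)-1\bigr)_+=o(\ell/L).
\]
So the vector $(\tilde Y_j(I_1),\dots,\tilde Y_j(I_p))$ equals the $i$-th unit vector with probability $\EE\tilde Y_j(I_i)+o(\ell/L)$, and its entries add up to $2$ or more with probability $o(\ell/L)$. Since $q\sim L/\ell$, the sum of these independent vectors has the required Poisson limit.

Finally we return to the Dirichlet condition. Fix a small $\delta>0$ and condition on $\phi_0\le\delta$. This does not change the laws of $x$ and of the $\tilde Y_j$, and \eqref{eq:block} remains true. For each endpoint $E$ of an $I_i$ we have $g^L_{x,E}(0)\le\theta_{0,L}(E)\le g^L_{x,E}(\delta)$. Apply Lemma \ref{lem:curve} with $w=0$. Part (ii) with $E'=E$, and part (i) with a Lipschitz majorant of an indicator function, give
\begin{align*}
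\PP\bigl(g^L_{x,E}(\delta)-g^L_{x,E}(0)>\delta^\alpha\bigr)&\le C\delta^\alpha,\\
\PP\bigl(\operatorname{dist}(g^L_{x,E}(0),\pi/2+\pi\Z)\le\delta^\alpha\bigr)&\le C\delta^\alpha+o(1).
\end{align*}
By \eqref{eq:count}, the number of eigenvalues of $H_{x,L}$ in $I_i$ therefore equals $X_{0,L}(I_i)$ for all $i$, outside an event of conditional probability $Cp\delta^\alpha+o(1)$. Letting $L\to\infty$ and then $\delta\to0$ completes the proof of Theorem \ref{th:2}.

\section{A concluding remark}
At a $1$-regular energy $E_0$ with $\gamma(E_0)=0$, a Poisson limit of positive intensity is impossible. Indeed, let $h=h_{E_0}$. The function $h^\sharp=(h\circ F_{E_0})\,\partial_\theta g$ is a probability density, and $\int_Mh\log(h^\sharp/h)=-2\gamma(E_0)=0$ by invariance and \eqref{eq:N}. Equality in Jensen's inequality gives $h^\sharp=h$. So $g^n_{x,E_0}$ carries $h(x,\cdot)$ to $h(T^nx,\cdot)$. These densities are uniformly bounded and have the same positive mass, which forces $\sup_{x,n}\|A^n_{E_0}(x)\|<\infty$. For $|E-E_0|\le R/L$ it follows that $\|A^n_E\|\le C_R$ for $n\le L$, and hence $|\partial_Eg^L_{x,E}|\le C_R^2L$. The eigenvalues in this window are therefore at least $\pi/(C_R^2L)$ apart.

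Our method leaves some cases open. For a fixed base $b$ it says nothing about large $\lambda$, and for fixed $b$ and $\lambda$ it gives only finitely many derivatives of $N$. We have also not treated the hyperbolic toral automorphisms considered in \cite{CS,BS}, for which the spaces $H^s$ would have to be replaced by anisotropic ones.

\appendix
\section{Schr\"odinger cocycles that are virtually expanding}
Here we prove Proposition. Fix $q=(x_0,\theta)\in M$. Its preimages under the iterates of $F_E$ correspond to the backward orbits $x_1,x_2,\dots$ with $Tx_j=x_{j-1}$. In this appendix, $\PP$ and $\EE$ refer to choosing each $x_j$ uniformly among the $b$ possibilities. Put
\[
v_0=e_\theta,\qquad v_j=A_E(x_j)^{-1}v_{j-1}.
\]
These vectors have the form $v_j=(\psi_j,\psi_{j+1})$. The $j$-th preimage of $q$ is $q_j=(x_j,\theta_j)$, where $\theta_j$ is the angle of $v_j$. By \eqref{eq:dg} and the chain rule,
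\[
D_{q_n}F_E^n=\begin{pmatrix}b^n&0\\ \lambda b^n\sigma_n&|v_n|^2\end{pmatrix},\qquad
\sigma_n=\sum_{j=1}^nb^{-j}f'(x_j)\psi_j^2 .
\]
The unit covectors at $q$ are $\lambda\zeta\,dx+\eta\,d\theta$ with $\zeta^2+\eta^2=1$. Hence
\begin{equation}\label{eq:Bf}
B^{2s}(F_E^n)=\sup_{q,\zeta,\eta}\ \EE\Bigl[\,|v_n|^{-2}\bigl(b^{2n}(\zeta+\sigma_n\eta)^2+|v_n|^4\eta^2\bigr)^{-s}\Bigr].
\end{equation}
The right-hand side is defined and continuous for all $(\lambda,E)$, including $\lambda=0$, where we take it as the definition of the left-hand side.

Let $S\ge1$ be an upper bound for $|\sigma_n|$. For $0<\rho\le1$ put
\[
W_n(\rho)=\sup_{q\in M}\ \sup_{t\in\R}\ \PP(|\sigma_n-t|\le\rho).
\]
If $|\eta|\le1/(4S)$, then $|\zeta+\sigma_n\eta|\ge1/2$. Otherwise $|\zeta+\sigma_n\eta|\ge\rho/(4S)$ outside an event of probability at most $W_n(\rho)$. Since $|v_n|^{-2}\le K_n$, we obtain
\begin{equation}\label{eq:Bb}
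B^{2s}(F_E^n)\le(4S)^{2s}K_n\bigl((b^n\rho)^{-2s}+K_n^{2s}\,W_n(\rho)\bigr).
\end{equation}

\subsection*{The case (a)}
First let $\lambda=0$ and fix $E\in[-2,2]$. Then $v_j$ does not depend on the backward orbit, and $K_j\le Cj^2$ for $j\ge1$. So $\sigma_n$ converges uniformly to a limit $\sigma(q)$, which is a function of the infinite backward orbit. We have $|\sigma-\sigma_n|\le Cn^2b^{-n}$, and $S$ can be chosen independently of $n$. Moreover
\begin{equation}\label{eq:self}
\sigma(q)=\sigma_j+b^{-j}|v_j|^2\,\sigma(q_j).
\end{equation}
Let $\operatorname{osc}(q)$ be the oscillation of $\sigma(q)$ over all backward orbits. It is a continuous function on $M$. We claim that it never vanishes. (A dichotomy of this kind for suspension semi-flows appears in \cite{T2}.)

Suppose that $\operatorname{osc}(q)=0$. By \eqref{eq:self}, the oscillation vanishes at all preimages of $q$. Let $\theta^*$ be a limit point of the angles $\theta_j$. Since $T^{-j}x_0$ is $b^{-j}$-dense, the oscillation vanishes on $\T\times\{\theta^*\}$, and hence on all preimages of this circle. Let $(\psi_j^*)$ be the sequence associated with $\theta^*$. Then, for every $x_0\in\T$ and $l\ge0$, the sum
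\[
\sum_{j\ge1}b^{-j}f'(x_j)(\psi^*_{j+l})^2
\]
does not depend on the backward orbit of $x_0$. If $E=2\cos\tau$ with $0<\tau<\pi$, then $\psi_j^*$ is a non-zero multiple of $\cos(j\tau+\tau')$ for some $\tau'$. If $E=\pm2$, then $\theta^*$ is the eigendirection of the parabolic matrix $A_E$, and $(\psi_j^*)^2=1/2$. In both cases $(\psi^*_j)^2$ is bounded and has a positive Ces\`aro mean. Averaging over $l$, we find that
\[
u(x_0)=\sum_{j\ge1}b^{-j}f'(x_j)
\]
does not depend on the backward orbit. The function $u$ is continuous and satisfies $b\,u\circ T=f'+u$. Integration gives $\int u=0$, so $u=U'$ for a function $U$ on $\T$. Then $f-(U\circ T-U)$ is constant, contrary to the assumption. This proves the claim.

Choose $\delta>0$ with $\operatorname{osc}\ge4\delta$ on $M$, and choose $d$ such that $|\sigma-\sigma_d|\le\delta/2$ always holds. Given any point of $M$ and any interval of length at most $\delta$, there is then a choice of $x_1,\dots,x_d$ all of whose continuations give a value of $\sigma$ outside the interval. Let $n$ be large. Given $x_1,\dots,x_j$ with $j\le n/4$, the condition $|\sigma(q)-t|\le2b^{-n/2}$ confines $\sigma(q_j)$, by \eqref{eq:self}, to an interval of length $4b^{j-n/2}|v_j|^{-2}\le\delta$. So it excludes at least one of the $b^d$ choices of the next $d$ points. Applying this for $j=0,d,2d,\dots$ and using $|\sigma-\sigma_n|\le b^{-n/2}$, we get
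\[
W_n(b^{-n/2})\le(1-b^{-d})^{\lfloor n/(4d)\rfloor}.
\]
By \eqref{eq:Bb}, $B^{2s}(F^n_E)$ decays exponentially in $n$ for each $s\ge2$, while $K_n$ grows at most polynomially. So the inequalities in Definition hold at $(0,E)$ for some $n$. By the continuity of \eqref{eq:Bf}, they hold in a neighborhood of $(0,E)$ in the $(\lambda,E)$-plane. The union of these neighborhoods is an open set containing $\{0\}\times[-2,2]$. It therefore contains $\{\lambda\}\times\Sigma$ for all small $\lambda>0$.

\subsection*{The case (b)}
Take $n=3$ and $\rho=b^{-5/2}$. For $E\in\Sigma$, the numbers $K_1,K_2,K_3$ and $S$ are bounded independently of $b$. By \eqref{eq:Bb} it suffices to show that $W_3(\rho)\to0$ uniformly in $E$ as $b\to\infty$.

The number $\psi_1$ depends only on $q$, the number $\psi_2$ depends only on $q$ and $x_1$, and $\psi_1^2+\psi_2^2\ge1/K_1$. If $\psi_1^2\ge1/(2K_1)$, the condition $|\sigma_3-t|\le\rho$ confines $f'(x_1)$ to an interval of length $O(b^{-1})$. Otherwise $\psi_2^2\ge1/(2K_1)$ and, given $x_1$, the condition confines $f'(x_2)$ to an interval of length $O(b^{-1/2})$. The preimages of a point are equally spaced and $f'$ is Lipschitz, so in both cases
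\[
W_3(\rho)\le\sup_{t\in\R}\operatorname{Leb}\{x\in\T:|f'(x)-t|\le Cb^{-1/2}\}
\]
with $C$ independent of $b$. The right-hand side tends to $0$, because the distribution of $f'$ has no atoms. This completes the proof of Proposition.

\end{document}
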